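# The Scaling Limit of Schnyder Drawings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schnyder's algorithm turns a triangulation, equipped with its maximal Schnyder wood, into a straight-line drawing. We determine the scaling limit of this drawing for a uniformly random triangulation. Its vertices, edges and faces converge to an explicit random gasket, jointly with the convergence of the triangulation to the Brownian sphere. The vertices accumulate on a set of positive and finite length, and macroscopic faces take up all of the area. We also prove that the monochromatic paths wind once for every three steps of a geodesic, up to an error with exponential tails.

## 1 Introduction

This paper describes what a large uniformly random triangulation looks like when it is drawn by Schnyder's algorithm. Let $\mathcal T_n$ be the set of rooted simple triangulations of a triangle with $n$ interior vertices, and let $T_n$ be uniform in $\mathcal T_n$. As a metric space, $T_n$ is well understood. Addario-Berry and Albenque [2] proved that, with distances multiplied by $\varepsilon_n=(3/(4n))^{1/4}$, it converges to the *Brownian sphere* of Le Gall [11] and Miermont [15].

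A *Schnyder wood* orients the interior edges of a triangulation and partitions them into three trees, with colours $1,2,3$. The monochromatic paths $P^1(v),P^2(v),P^3(v)$ from an interior vertex $v$ cut the triangulation into three regions. Schnyder [17, 18] showed that using the proportions of faces in these regions as barycentric coordinates for $v$ gives a planar straight-line drawing. Every triangulation has a unique *maximal* Schnyder wood, that is, one without anticlockwise directed cycles [7]. This gives a canonical drawing $\Phi_n$ of $T_n$ in the triangle $\Delta$ spanned by the standard basis vectors $e_1,e_2,e_3$ of $\mathbb R^3$. Such drawings were one motivation for the study of infinite Schnyder woods by Addario-Berry, Hogan, Michel and Scott [3].

To describe the limit, let $(\mathbb S,D,\mu,\rho)$ be the Brownian sphere, with area measure $\mu$ of mass one and root $\rho$. As $r$ increases, the components of $\{x:D(\rho,x)>r\}$ shrink, and at countably many radii one of them splits in two. We call the two pieces created by a split *sibling branches*, and write $\bar B$ for the sibling of $B$. Independently for each split, give the siblings distinct colours $\kappa(B),\kappa(\bar B)\in\{1,2,3\}$, uniformly among the six choices. Put
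$$\Psi(x)=\sum_{B\,:\,x\in\bar B}\mu(B)\,e_{\kappa(B)}. \tag{1.1}$$
Let $\nu$ be the image of $\mu$ under $\Psi$. We call its support $\Gamma$ the *Schnyder gasket*.

Geometrically, a component of area $a+b$ occupies a copy of $\Delta$ scaled by $a+b$. When it splits into branches of areas $a$ and $b$, these move to copies scaled by $a$ and $b$ in two random corners. The two copies touch at a point. The remaining parallelogram is cut, along its diagonal through that point, into two open triangles $F(B)$ and $F(\bar B)$.

**Theorem 1.1.** *The triangulations $T_n$ can be coupled with the coloured Brownian sphere so that the following hold almost surely.*

1. *The rescaled metric spaces $T_n$ and $\mathbb S$ embed isometrically in a common space in which $T_n\to\mathbb S$. For $\mu$-almost every $x$, we have $\Phi_n(w_n)\to\Psi(x)$ for every sequence of vertices $w_n\to x$.*
2. *The empirical measure of the drawn vertices converges weakly to $\nu$, and the set of drawn vertices converges to $\Gamma$ in Hausdorff distance.*
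3. *The union of the drawn edges converges in Hausdorff distance to $\Delta\setminus\bigcup_BF(B)$.*
4. *The closure of each $F(B)$ is a limit of drawn faces. The areas of the faces, as decreasingly ordered fractions of the area of $\Delta$, converge in $\ell^1$ to the decreasing rearrangement of $(\mu(B)\mu(\bar B))_B$.*

In particular, a number of faces that is bounded in probability covers $99\%$ of the drawing, and the large faces come in pairs of asymptotically equal area. The limit is not determined by the Brownian sphere, since the colours are additional randomness. This contrasts with the Cardy embedding, under which uniform triangulations converge to Liouville quantum gravity [10]. The gasket is explicit enough for exact computations.

**Theorem 1.2.** *Almost surely, $\Gamma$ has positive and finite one-dimensional Hausdorff measure. Let $(\zeta_1,\zeta_2,\zeta_3)$ be the limit in distribution of the position of a uniform vertex of $T_n$. Then for $s_1,s_2,s_3>0$, the expectation $\mathbf E\big(s_1^2\zeta_1+s_2^2\zeta_2+s_3^2\zeta_3\big)^{1/2}$ is the unique positive solution $y$ of*
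$$\sum_{c=1}^3(y-s_c)\sqrt{y+2s_c}=0 .$$

The drawing has this shape because the three paths from a vertex spiral tightly around each other, as observed in [3]. Let $d(v)$ be the distance from $v$ to the boundary, and let $G$ be a geodesic realising it. The *winding number* $\operatorname{wind}(G,P^c(v))$ is the signed number of times that $P^c(v)$ crosses $G$ from left to right. On the basis of simulations and of their half-plane model, the authors of [3, Section 6.4] predicted that it is close to $d(v)/3$ for a typical vertex. We prove this in a strong form.

The *leftmost walk* $L(e)$ starts with the directed edge $e$, always leaves a vertex by the first outgoing edge clockwise from the edge by which it entered, and stops at the boundary. Let $\delta(v)$ be the maximum of
$$\big|\operatorname{wind}(G,P^c(v))-d(v)/3\big|+\big||L(e)|-d(v)\big|$$
over all colours $c$, all geodesics $G$ from $v$ to the boundary, and all edges $e$ leaving $v$.

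**Theorem 1.3.** *There is a constant $C$ such that, for all $n$ and $t$, a uniform interior vertex $V$ of $T_n$ satisfies $\mathbf P(\delta(V)\ge t)\le Ce^{-t/C}$. Consequently, $\max_v\delta(v)\le 2C\log n$ with probability tending to one.*

The link between winding and the excess length of leftmost walks is due to [2], where that excess was shown to be $o(n^{1/4})$.

Finally, we mention the closest earlier work on scaling limits of Schnyder woods. Chapuy [8] found the limit law of the height of a uniform vertex in one canonical Schnyder tree of $T_n$; see [5] for a related general theory of tree limits. Li, Sun and Watson [13] proved that the Schnyder positions of finitely many uniform vertices converge for uniform *wooded* triangulations (see also [6]). That model weights a triangulation by its number of woods, and lies in a different universality class. The device of decorating the branch points of a continuum tree with independent signs comes from the Brownian separable permuton [4, 14]. We know of no earlier limit theorem for Schnyder's drawing of a uniform triangulation.

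### 1.1 Outline

In Section 2 we recall the encoding of triangulations by labelled trees, and its scaling limit. In Section 3 we prove the combinatorial fact behind Theorem 1.1: the region of $v$ that contains another vertex can be read off, modulo $3$, from the smallest label on the tree path between them. In Section 4 we construct the gasket and prove Theorem 1.2. In Section 5 we show that the relevant residues are asymptotically independent and uniform, and deduce Theorem 1.1. In Section 6 we prove Theorem 1.3.

## 2 Preliminaries

Colours are read modulo $3$. In a rooted tree, $[x,y]$ is the path from $x$ to $y$, and $x\wedge y$ is their last common ancestor. Every vertex counts as its own ancestor. The letter $C$ and the notation $O(\cdot)$ refer to absolute constants. Proofs end with $\square$, and proofs of claims inside them end with $\blacksquare$.

### 2.1 Schnyder woods

Tutte's formula [19] gives $|\mathcal T_n|\sim \mathrm{const}\cdot\alpha^nn^{-5/2}$, where $\alpha=256/27$. Let $T\in\mathcal T_n$ have boundary vertices $v_1,v_2,v_3$ in clockwise order. A Schnyder wood is an orientation and colouring of the interior edges such that:

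- every interior vertex has three outgoing edges, coloured $1,2,3$ in clockwise order;
- an edge entering an interior vertex does so between the outgoing edges of the other two colours;
- every interior edge at $v_c$ is incoming and has colour $c$.

The orientation determines the colouring [7]. We always use the maximal wood. The path $P^c(v)$ ends at $v_c$. Let $R_c(v)$ be the closed region bounded by $P^{c-1}(v)$, $P^{c+1}(v)$ and the edge $v_{c-1}v_{c+1}$. Thus $R_{c-1}(v)$ lies on the right of $P^c(v)$, and $R_{c+1}(v)$ lies on its left. The $c$-th coordinate of $\Phi(v)$ is the number of faces in $R_c(v)$ divided by $2n+1$, and $\Phi(v_c)=e_c$.

**Theorem 2.1** (Schnyder [17, 18])**.** *The three paths from an interior vertex $v$ meet only at $v$. If an interior vertex $w$ lies in $R_c(v)$, then $R_c(w)\subseteq R_c(v)$. The map $\Phi$ gives a planar straight-line drawing of $T$.*

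For interior vertices $v,w$, write $\chi(v,w)=c$ if $w$ lies in the interior of $R_c(v)$. If $w$ lies on one of the three paths from $v$, then $\chi(v,w)$ is undefined. Theorem 2.1 implies that
$$\chi(v,w)=c\ \Longrightarrow\ v\notin R_c(w), \tag{2.1}$$
since otherwise $R_c(v)=R_c(w)$ would have $w$ on its boundary.

### 2.2 Labelled trees

A *labelled tree* is a rooted plane tree with integer labels $\ell$, in which the children of each vertex $x$ have labels in $\{\ell(x)-1,\ell(x),\ell(x)+1\}$, weakly increasing in clockwise order. We attach two dangling half-edges, called *stems*, to each vertex so as to separate these three groups of children.

A *corner* is an angle between consecutive edges or stems. The *contour* lists the corners in a clockwise tour of the tree, with the root corner appearing both first and last. The label of a corner of $x$ is $\ell(x)$ plus the number of stems of $x$ that precede it. Corner labels rise by one at each stem and fall by one along each side of an edge.

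Let $\mathcal W_n$ be the set of labelled trees whose root has label $0$ and whose $n$ other vertices have positive labels. The *closure* of $\tau\in\mathcal W_n$ is defined as follows.

- Call the root $v_3$ and delete its stems, so that all its remaining corners have label $2$. Give it a parent $v_2$ and a grandparent $v_1$, with $\ell(v_2)=-1$ and $\ell(v_1)=-2$. Extend the contour by one corner of $v_2$, labelled $1$, and one corner of $v_1$, labelled $0$.
- At every other vertex $x$, the first stem, the second stem and the edge to the parent are immediately preceded by corners labelled $\ell(x)$, $\ell(x)+1$ and $\ell(x)+2$. These are their *tail corners*, and each inherits the label of its tail corner.
- The *head corner* of a stem or edge labelled $k$ is the first later corner labelled $k-1$. Extend every stem clockwise around the tree to its head corner, without crossings, and add the edge $v_3v_1$.

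The following is the bijection of Poulalhon and Schaeffer [16], in the labelled form of [2, Section 5] up to a shift of the labels. Those papers call the orientation minimal.

**Theorem 2.2.** *Closure is a bijection from $\mathcal W_n$ to $\mathcal T_n$. Directing each interior edge from its tail corner to its head corner gives the orientation of the maximal Schnyder wood.*

Colouring every edge by its label modulo $3$ satisfies the Schnyder conditions, so this is the colouring of the maximal wood. Edge labels fall by one at each step of a leftmost walk. Hence, for every edge $e$ leaving $v$,
$$\big||L(e)|-\ell(v)\big|\le2\qquad\text{and}\qquad d(v)\le\ell(v). \tag{2.2}$$

Let $h(x,y)$ be the smallest vertex label on $[x,y]$. All corners from the tail to the head of an edge labelled $k$ have label at least $k-1$, which gives the following.

**Observation 2.3.** *Every vertex visited by the contour between the two corners of an interior edge $xy$, inclusive, has label at least $\max(\ell(x),\ell(y))-3$. In particular, $h(x,y)\ge\max(\ell(x),\ell(y))-3$.*

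We also need some counting facts. Sequences of labelled trees with a prescribed root label, counted by vertices, have generating function $\varphi=1/(1-t\varphi^3)$. Thus $\varphi=1+t\varphi^4$, and $\varphi$ has a square-root singularity at $1/\alpha$, with $\varphi(1/\alpha)=4/3$.

A *bead with step* $j\in\{-1,0,1\}$ is a labelled tree, up to a shift of labels, with a marked leaf that is a child of the root and whose label exceeds the root's by $j$. Its *size* $|\gamma|$ does not count the marked leaf. The marked leaf and the stems cut the other children of the root into four sequences. So beads with step $j$ have generating function $t\varphi^4$, and
$$\sum_{\gamma\text{ with step }j}\alpha^{-|\gamma|}=\frac13 . \tag{2.3}$$

**Lemma 2.4.** *There are $\Theta(\alpha^mm^{-3/2})$ labelled trees with $m$ vertices and root label $0$. The mean of $\max|\ell|$ over these trees is $O(m^{1/3})$.*

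*Proof.* The generating function is $t\varphi^3$, which gives the first assertion. Trees with a marked vertex $x$, weighted by $y^{\ell(x)}$, have generating function
$$\frac{t\varphi^3}{1-(\varphi-1)(y+1+y^{-1})}.$$
For $m\ge2$, take $t=\alpha^{-1}(1-1/m)$ and $y=\exp(\pm cm^{-1/4})$, with $c>0$ a small constant. The function is then $O(m^{1/2})$, so its $m$-th coefficient is $O(\alpha^mm^{1/2})$. Hence $\exp(cm^{-1/4}\max|\ell|)$ has mean $O(m^2)$. Jensen's inequality now bounds the mean of $\max|\ell|$ by $O(m^{1/4}\log m)$. $\square$

### 2.3 The Brownian sphere and its cactus

Let $(\mathbb T,d_{\mathbb T})$ be the Brownian continuum random tree, and let $Z$ be Brownian motion indexed by $\mathbb T$. The minimum of $Z$ is attained at a unique contour time [12], and hence at a leaf $\rho$. We reroot at $\rho$ and shift $Z$ so that $Z(\rho)=0$. Both $\mathbb T$ and $\mathbb S$ are quotients of $[0,1]$, and $D$ is a measurable function of the processes $d_{\mathbb T}$ and $Z$. We write $\mu$ for the image of Lebesgue measure in any such quotient.

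Let $\tau_n\in\mathcal W_n$ encode $T_n$. Let $u_n(t)$ be the child endpoint of the $\max(1,\lceil2nt\rceil)$-th edge traversed by the contour. If $t$ is uniform in $[0,1]$, then $u_n(t)$ is a uniform interior vertex.

**Theorem 2.5** (Addario-Berry and Albenque [2])**.** *In distribution, for uniform convergence in $s,t\in[0,1]$,*
$$\Big((3n)^{-1/2}d_{\tau_n}(u_n(s),u_n(t)),\ \varepsilon_n\ell(u_n(t)),\ \varepsilon_nd_{T_n}(u_n(s),u_n(t))\Big)\longrightarrow\big(d_{\mathbb T}(s,t),Z(t),D(s,t)\big).$$

This is established in the proof of [2, Theorem 1.1] for the tree rooted at a uniform corner. Moving the root shifts all labels by a constant, up to a bounded error, so the form above follows from the uniqueness of the minimum of $Z$.

In any tree, the distance from $z$ to $[x,y]$ is $(d(x,z)+d(z,y)-d(x,y))/2$. Since $Z$ is continuous, it follows that, jointly and uniformly,
$$\varepsilon_nh(u_n(s),u_n(t))\longrightarrow H(s,t):=\min\{Z(z):z\text{ on the segment of }\mathbb T\text{ from }s\text{ to }t\}. \tag{2.4}$$

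The *Brownian cactus* $\mathbb K$ is the quotient of $\mathbb T$ by the pseudometric $Z(x)+Z(y)-2H(x,y)$. Curien, Le Gall and Miermont [9] showed that $\mathbb K$ is a compact real tree and a quotient of $\mathbb S$. They also showed that $H(x,y)$ is the supremum, over curves from $x$ to $y$ in $\mathbb S$, of the distance from the curve to $\rho$.

Root $\mathbb K$ at $\rho$, so that $H(x,y)$ is the height of the last common ancestor of $x$ and $y$ in $\mathbb K$. Write $\mathbb K_s$ for the set of descendants of $s$, including $s$. The components of $\mathbb K_s\setminus\{s\}$ are the components *above* $s$. The branches of the introduction correspond to the components above the branch points of $\mathbb K$.

Let $X_1,X_2,\dots$ be independent samples from $\mu$.

**Lemma 2.6.** *The following hold almost surely.*

1. *Consider nondegenerate segments of $\mathbb T$ whose ends are sample points or branch points of $\mathbb T$. On each, $Z$ has a unique minimum, which is positive and is not at an end. Two such segments with disjoint interiors have different minima.*
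2. *On $\mathbb K$, the measure $\mu$ has full support, has no atoms, and is carried by the leaves. There is one component above $\rho$, and there are at most two above any point. Every nondegenerate segment contains a branch point.*

*Proof.* In (1) there are countably many segments, and none contains $\rho$. Given the unrooted tree, the increments of $Z$ along segments with disjoint interiors are independent Brownian motions. This gives (1).

The support is full because $\mathbb K$ is a continuous image of $[0,1]$. The point $X_1$ is a leaf of $\mathbb T$, and $Z$ immediately takes values below $Z(X_1)$ along any segment leaving it. So $H(X_1,y)<Z(X_1)$ for all $y\ne X_1$, and the image of $X_1$ is a leaf of $\mathbb K$ with mass zero.

Every component above a point is open, and so contains a sample point. Three components above one point would give $H(X_i,X_j)=H(X_j,X_k)=H(X_i,X_k)$ for distinct $i,j,k$, and two above $\rho$ would give $H(X_i,X_j)=0$. Both contradict (1). Finally, the interior of a segment without branch points would be an open set of mass zero. $\square$

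## 3 Schnyder regions from labelled trees

This section is deterministic. In Section 3.1 we locate the three paths from a vertex within the labelled tree. In Section 3.2 we use this to compute $\chi$.

### 3.1 Monochromatic paths

Fix an interior vertex $v$, and put $g(x)=h(v,x)$. The *spine* is the set of ancestors of $v$. For $-2\le k<\ell(v)$, let $a_k$ be the spine vertex closest to $v$ with label $k$. For $k\ge\ell(v)$, let $a_k=v$. By "the paths" we mean $P^1(v)$, $P^2(v)$ and $P^3(v)$.

**Lemma 3.1.** *The path $P^c(v)$ is the concatenation of paths $P_k$, over $1\le k\le\ell(v)+2$ with $k\equiv c$, where $P_k$ runs from $a_k$ to $a_{k-3}$ along edges labelled $k$. Every internal vertex $z$ of $P_k$ satisfies*
$$k-2\le g(z)\le\ell(z)\le k-1 .$$
*In particular, $\ell(z)\le g(z)+1$ for every vertex $z$ on the paths.*

*Proof.* The vertex $a_k$ has an outgoing edge labelled $k$, and $g(a_k)\ge k-2$. Consider any edge labelled $k$ from a vertex $x$ with $g(x)\ge k-2$ to a vertex $y$. The corners from its tail up to but excluding its head have labels at least $k$. Their vertices therefore have labels at least $k-2$, and so lie in the subtree $\{g\ge k-2\}$. The contour reaches the head corner along a tree edge from this subtree.

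If $\ell(y)\in\{k-2,k-1\}$, then $g(y)\ge k-2$, and the outgoing edge of colour $k$ at $y$ has label $k$. Otherwise $\ell(y)=k-3$. The head corner then has label $\ell(y)+2$, so it is reached from a child of $y$. The only vertex outside $\{g\ge k-2\}$ with a child inside is $a_{k-3}$. $\square$

Say that $P_k$ *scans* the corners from the tail to the head of each of its edges, inclusive. Scanned corners have label at least $k-1$, with equality exactly at the head corners of $P_k$. At an internal vertex $y$, the path passes from a corner of $y$ to a later one. In doing so it *skips* only corners of $y$ and entire subtrees of children of $y$. We will use the following consequence:

$(\ast)$ *If $x$ is not an ancestor of $a_k$, and $P_k$ scans a corner in the subtree of $x$, then $P_k$ scans the first corner of $x$, and so $\ell(x)\ge k-1$.*

Indeed, the earliest scanned corner in this subtree cannot be a tail corner of $P_k$, as its vertex would have been entered before. So its predecessor in the contour is also scanned, and must lie outside the subtree.

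**Lemma 3.2.** *Let $z\neq v$.*

1. *Suppose $z$ lies on the spine and on the paths, and let $z'$ be its child on the spine. Then $P_{g(z')+2}$ enters $z$ at the corner that the contour reaches when it returns from $z'$.*
2. *Suppose $z$ lies on the paths but not on the spine. Then $P_{\ell(z)+1}$ enters $z$ at its first corner, and no ancestor of $z$ off the spine has a smaller label than $z$.*
3. *Suppose $\ell(z)=g(z)=m\le g(v\wedge z)-2$. Then $z$ lies on the paths if and only if no two consecutive vertices of $[v,z]$ have label $m$.*

*Proof.* (1) Let $P_k$ enter $z$. As $\ell(z)\le k-1$, the vertex $z$ is a strict ancestor of $a_k$, so its first corner precedes the start of $P_k$. The head corner is therefore reached from a child $y$ of $z$, whose last corner is scanned and has label $k$. Thus $\ell(y)=k-2$, and $(\ast)$ forces $y=z'$. The proof of Lemma 3.1 gives $g(y)\ge k-2$, so $g(z')=k-2$.

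(2) Let $P_k$ enter $z$. By $(\ast)$, every ancestor of $z$ off the spine, including $z$, has its first corner scanned and has label at least $k-1$. Since $\ell(z)\le k-1$, the assertion follows.

(3) Put $k=m+1$. Then $a_k$ is a strict ancestor of $v\wedge z$. Its child $x_0$ on the spine has label $k+1$, and so comes after the first stem of $a_k$. The subtree of $x_0$ thus lies between the start and the end of $P_k$ in the contour. It is not skipped at any ancestor of $a_k$, since $P_k$ starts at $a_k$.

Now follow $[x_0,z]$, on which all labels are at least $m$. A vertex with label greater than $m$ is not entered by $P_k$, so nothing is skipped there. A vertex with label $m$ whose first corner is scanned is entered at that corner and left by its second stem. This skips its children labelled $m$, but not those labelled $m+1$. So the first corner of $z$ is scanned exactly when no two consecutive vertices have label $m$. By (2), this proves the assertion. $\square$

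### 3.2 The region containing a vertex

Lemma 3.1 implies that, for interior vertices $v,w,w'$,
$$h(w,w')>h(v,w)+1\ \Longrightarrow\ \chi(v,w)\text{ and }\chi(v,w')\text{ are defined and equal}. \tag{3.1}$$
Indeed, every $z\in[w,w']$ then has $g(z)=h(v,w)<\ell(z)-1$, so $[w,w']$ avoids the paths.

Let $m=h(v,w)$. Call a vertex of $[v,w]$ *low* if its label is at most $m+1$. Call a tree path *flat* if its smallest label occurs at two consecutive vertices.

**Theorem 3.3.** *Let $v,w$ be interior vertices, and let $m=h(v,w)$.*

1. *If no low vertex is an ancestor of $w$, then $\chi(v,w)=m+1$.*
2. *If no low vertex is an ancestor of $v$, and $w$ is not low, then $\chi(v,w)=m+2$ when $[v,w]$ is flat, and $\chi(v,w)=m$ otherwise.*

*Proof.* (1) Let $u=v\wedge w$. Then $g(u)=m\ge1$, and $\chi(v,w)=\chi(v,u)$ by (3.1). Follow the spine from $u$ towards the root until the first vertex $z$ on the paths. This occurs no later than $a_{m-1}$, so the preceding vertex $z'$ has $g(z')=m$. By Lemma 3.2(1), $P_{m+2}$ enters $z$ at the corner just clockwise of the edge $zz'$. That edge is therefore on the right of the path. Hence $z'$, and with it $u$, lies in $R_{m+1}(v)$.

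(2) By Lemma 3.2(3), the first vertex labelled $m$ on $[v,w]$ lies on the paths. Let $z$ be the last vertex of $[v,w]$ on the paths. By Lemma 3.2(2), $z$ has label $m$, and $P_{m+1}$ enters $z$ at its first corner and leaves by its second stem. In particular $z\ne w$. Let $z'$ be the next vertex towards $w$.

If $[v,w]$ is flat, Lemma 3.2(3) shows that $z,z'$ is the first pair of consecutive vertices labelled $m$. The edge $zz'$ then precedes the second stem, so it lies on the left of $P_{m+1}$, and $w\in R_{m+2}(v)$. Otherwise $z$ is the last vertex labelled $m$, and $\ell(z')=m+1$. The edge $zz'$ then lies on the right, and $w\in R_m(v)$. $\square$

**Observation 3.4.** *Suppose $(v,w)$ satisfies one of the hypotheses of Theorem 3.3, and $h(v,v')>h(v,w)+1$. Then $\chi(v',w)=\chi(v,w)$.*

Indeed, $[v,w]$ and $[v',w]$ have the same low vertices. None of them lies on $[v,v']$, so each is an ancestor of both $v$ and $v'$ or of neither.

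## 4 The Schnyder gasket

We first record the basic geometry of the limit, and then prove Theorem 1.2.

### 4.1 Defining the gasket

Formula (1.1) defines $\Psi(s)$ for every $s\in\mathbb K$. Since $\mu([\rho,s])=0$, the coordinates of $\Psi(s)$ sum to $1-\mu(\mathbb K_s)$. So
$$\Delta(s):=\Psi(s)+\mu(\mathbb K_s)\,\Delta$$
is a triangle inside $\Delta$. For a leaf it is the single point $\Psi(s)$.

Let $s$ be a branch point with branches $B$ and $\bar B$. Write $i=\kappa(B)$ and $j=\kappa(\bar B)$, and let $k$ be the third colour. Put
$$p(a,b)=\Psi(s)+\mu(B)e_a+\mu(\bar B)e_b. \tag{4.1}$$
Then $\Delta(s)$ is divided into *four pieces* with disjoint interiors:

- the closed triangle $\Delta(B)$ with corners $p(\cdot,j)$;
- the closed triangle $\Delta(\bar B)$ with corners $p(i,\cdot)$;
- the open triangle $F(B)$ with corners $p(i,j),p(k,j),p(k,k)$;
- the open triangle $F(\bar B)$ with corners $p(i,j),p(i,k),p(k,k)$.

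The triangles $\Delta(s)$ decrease as $s$ moves away from $\rho$, and $\Delta(s)\subseteq\Delta(B)$ whenever $s\in B$. It follows that the sets $F(B)$ are pairwise disjoint, and avoid the boundaries of all the triangles just defined. The set $F(B)$ takes up a fraction $\mu(B)\mu(\bar B)$ of the area of $\Delta$. Two independent sample points almost surely lie in exactly one ordered pair of sibling branches, so
$$\sum_B\mu(B)\mu(\bar B)=1. \tag{4.2}$$

**Lemma 4.1.** *Almost surely, all corners of all triangles $\Delta(s)$ and $\Delta(B)$ lie in $\Gamma$, and every $\Delta(B)$ has a point of $\Gamma$ in its interior.*

*Proof.* Between a branch point and any branch point strictly above it there are infinitely many others. There are countably many such pairs. So almost surely, along every nondegenerate segment directed away from $\rho$, the branches followed by the segment take all three colours, and so do their siblings.

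Let $s\neq\rho$, and fix a colour $c$. Choose branches $B_m\ni s$ of colour $c$ whose base points increase to $s$. The triangles $\Delta(\bar B_m)$ have positive $\nu$-mass and shrink to the corner $\Psi(s)+\mu(\mathbb K_s)e_c$, so this corner lies in $\Gamma$. The same argument applies to $\Delta(B)$ and to $\Delta(\rho)$, using base points that decrease to the base of $B$ within $B$, or to $\rho$.

Finally, let $y$ be a leaf in $B$. Branches of all three colours split off within $B$ on the way to $y$, so $\Psi(y)$ is interior to $\Delta(B)$. $\square$

### 4.2 Length and one-point law

**Proof of Theorem 1.2.** We treat the two bounds on the Hausdorff measure first.

**Claim 4.2.** *The set $\Gamma$ can be covered by $O(1/\varepsilon)$ discs of radius $O(\varepsilon)$.*

*Proof.* The set $\mathbb K^\varepsilon=\{s:\mu(\mathbb K_s)\ge\varepsilon\}$ is a closed subtree with at most $1/\varepsilon$ leaves. Let $y$ be a leaf of $\mathbb K$, and let $s$ be its last ancestor in $\mathbb K^\varepsilon$. The component above $s$ containing $y$ has mass at most $\varepsilon$, so $\Psi(y)$ is within $O(\varepsilon)$ of a corner of $\Delta(s)$.

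Deleting the root, leaves and branch points of the tree $\mathbb K^\varepsilon$ leaves at most $2/\varepsilon$ segments. Along each, the triangles $\Delta(s)$ are nested, and the total decrease in their sizes over all the segments is at most $1$. So the corners of all $\Delta(s)$ with $s\in\mathbb K^\varepsilon$ can be covered as claimed. $\blacksquare$

An *upright triangle of size* $|\Lambda|=r$ is a translate $\Lambda$ of $r\Delta$ lying in the plane of $\Delta$.

**Claim 4.3.** *Every upright triangle satisfies $\nu(\Lambda)\le|\Lambda|$.*

*Proof.* A nonempty intersection of upright triangles is upright. If two upright triangles inside $\Lambda$ have disjoint interiors, their sizes sum to at most $|\Lambda|$. For disjoint branches $B_1,\dots,B_m$, splitting at their last common ancestor and using induction therefore gives
$$\sum_a|\Lambda\cap\Delta(B_a)|\le|\Lambda|.$$
Choose disjoint branches, each of mass at most $\varepsilon$, with total mass at least $1-\varepsilon$. Those $\Delta(B_a)$ that meet $\Lambda$ lie in an upright triangle of size $|\Lambda|+3\varepsilon$. Applying the inequality to that triangle gives $\nu(\Lambda)\le|\Lambda|+4\varepsilon$. $\blacksquare$

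Claim 4.2 shows that the one-dimensional Hausdorff measure of $\Gamma$ is finite. Claim 4.3 and the mass distribution principle show that it is positive.

By Theorem 1.1, whose proof does not use this subsection, $\zeta$ has the law of $\Psi(X_1)$. By rerooting invariance [12], we may take $X_1$ to be the original root of the Brownian tree. The branches $B$ with $X_1\in\bar B$ then correspond to the components of $\{x\in\mathbb T:Z(x)>H(X_1,x)\}$. These are the *excursions above the minimum* of Abraham and Le Gall [1].

We use their results in the following form [1, Sections 2.5, 6 and 7]. Let $\mathbb N_0$ be the excursion measure of the Brownian snake, under which the total mass $\sigma$ satisfies $\mathbb N_0(1-e^{-s^2\sigma/2})=s/2$. In a Poisson process of intensity $\mathbb N_0$, the excursions above the minimum correspond to the jumps of a $3/2$-stable continuous-state branching process started from $1$. Given this process they are independent, and the mass $M$ of the excursion corresponding to a jump $z$ satisfies $\mathbf Ee^{-s^2M/2}=(1+sz)e^{-sz}$.

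Colour these excursions independently and uniformly, and let $M_c$ be the total mass of colour $c$. By scaling and the exponential formula,
$$\mathbf E\exp\Big(-\tfrac12\sum_cs_c^2M_c\Big)=\exp\Big(-\tfrac12\mathbf E\big(\textstyle\sum_cs_c^2\zeta_c\big)^{1/2}\Big). \tag{4.3}$$
The left side is also the mean of the product of $\psi(z)=\frac13\sum_c(1+s_cz)e^{-s_cz}$ over all jumps $z$. By Lamperti's time change, these are the jumps of a centred, spectrally positive $3/2$-stable process $Y$, run from $1$ until it hits $0$. A direct computation gives
$$\int_0^\infty\big(e^{-\lambda z}\psi(z)-1+\lambda z\big)z^{-5/2}\,dz=\frac{4\sqrt\pi}9\sum_c\Big(\lambda-\frac{s_c}2\Big)\sqrt{\lambda+s_c}.$$
The right side changes sign on $(0,\infty)$. For any positive zero $\lambda$, the process $e^{-\lambda Y_t}\prod_{u\le t}\psi(Y_u-Y_{u-})$ is a martingale, and it is bounded until $Y$ hits $0$. By optional stopping, (4.3) equals $e^{-\lambda}$. Hence the zero is unique, and $y=2\lambda$ gives the stated equation. $\square$

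## 5 Convergence of the drawing

We prove Theorem 1.1 in three steps.

1. **Colours are independent.** The values of $\chi$ between sample vertices converge to the colours of the branches.
2. **Vertices converge.** We find all possible limits of $\Phi_n(w_n)$, for arbitrary vertices $w_n$.
3. **Edges and faces converge.** We determine which of these limits can be joined by an edge.

### 5.1 Step 1: Colours are independent

Let $U_1,U_2,\dots$ be independent and uniform in $[0,1]$. Put $V_i=u_n(U_i)$, and let $X_i$ be the image of $U_i$ in the limit. For $i\ne j$, let $B_{ij}$ be the branch with $X_j\in B_{ij}$ and $X_i\in\bar B_{ij}$.

**Lemma 5.1.** *Jointly with Theorem 2.5 and the times $U_i$, the array $(\chi(V_i,V_j))_{i\ne j}$ converges in distribution to $(\kappa(B_{ij}))_{i\ne j}$.*

*Proof.* Fix $k\ge2$. We regard $V_1,\dots,V_k$ as given by $k$ marked steps of the contour, so that there are $(2n)^k|\mathcal W_n|$ marked trees of size $n$.

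Call a marked tree *regular* if the following hold. First, the $V_i$ and their pairwise last common ancestors are $2k-1$ distinct vertices. These cut the subtree spanned by the marks into $2k-2$ *arcs*. Second, the smallest label $m_A$ on each arc $A$ does not occur at an end of $A$. We order the arcs by a fixed rule depending only on the sets of marks descending from them. Let $f_A$ be the indicator that $A$ is flat.

By Theorem 2.5 and Lemma 2.6(1), a uniform marked tree is regular with high probability, and each $m_A$ tends to infinity in probability.

**Claim 5.2.** *The pairs $(m_A\bmod3,f_A)$ converge to independent uniform elements of $\mathbb Z_3\times\{0,1\}$, independent of $(d_{\mathbb T},Z,U_1,\dots,U_k)$.*

*Proof.* We generate an almost uniform marked tree by making random insertions into a slightly smaller one.

A *chain* is a sequence of beads, with the root of each identified with the marked leaf of the previous one. Its *word* is the sequence of steps, and its size is the sum of the sizes. Let $\mathcal U$ be the set of words that start with $+1$ and whose partial sums first return to $0$ at the end. Writing $*$ for any finite concatenation, consider the two sets of words
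$$\mathcal A_1=\mathcal U^*\,0,\qquad\mathcal A_0=(\mathcal U\cup\{0\})^*\,(-1)\,\mathcal U^*\,(+1).$$
Give each letter weight $1/3$. By recurrence of the random walk, $\mathcal U$ has weight $1/3$. So $\mathcal A_1$ has weight $\frac32\cdot\frac13=\frac12$, and $\mathcal A_0$ has weight $3\cdot\frac13\cdot\frac32\cdot\frac13=\frac12$. By (2.3), the weights $\alpha^{-|\gamma|}$ form a probability distribution on the chains $\gamma$ with words in $\mathcal A_0\cup\mathcal A_1$.

Read each arc away from the root. To *insert* $\gamma$ into $A$, let $x$ be the first vertex of $A$ labelled $m_A$. Replace the subtree of $x$ by $\gamma$, and reattach that subtree at the final marked leaf. No old label changes, and regularity is preserved.

- If the word is in $\mathcal A_1$, then $m_A$ is unchanged and $A$ becomes flat. The chain runs from the first minimum to the end of the first flat step at the minimum.
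- If the word is in $\mathcal A_0$, then $m_A$ falls by one and $A$ is not flat. The chain runs from the first vertex labelled one more than the new minimum to the vertex after the last minimum.

In both cases, the chain and the original tree can be recovered from the result.

Fix $M$, and sample $M$ independent chains for each arc. Let $q$ be their total size. Take a uniform marked tree of size $n-q$, the *input*, and insert the chains in turn. Call the outcome *valid* if the input is regular and all new labels are positive.

For each fixed choice of chains, the outcome is valid with high probability as $n\to\infty$. Distinct valid outcomes give distinct marked trees of size $n$, and each has probability
$$\frac{\alpha^{-q}}{(2n-2q)^k|\mathcal W_{n-q}|}=\frac{1+o(1)}{(2n)^k|\mathcal W_n|}.$$
Finitely many choices of chains carry almost all of the probability. Hence the output is asymptotically uniform in total variation.

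For fixed chains, the rescaled tree distances, labels and marked times of the input and output differ by $o(1)$ in probability. Their limit law does not depend on the chains. The indicators $f_A$ of the output are determined by the last chain in each arc. They are therefore independent fair bits, asymptotically independent of the scaling limit.

Now condition on the input, on the sizes of all chains, and on the last chain in each arc. The remaining chains are still independent, and there are chains of size two of both kinds. For large $M$, each arc receives many chains of size two with probability close to one. So the numbers of insertions from $\mathcal A_0$ in the different arcs are conditionally independent and close to uniform modulo $3$, with an average error that does not depend on $n$. The same then holds for the output minima $m_A$. Letting $n\to\infty$ and then $M\to\infty$ proves the claim. $\blacksquare$

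Let $i\neq j$ be at most $k$. By Lemma 2.6(1), with high probability all low vertices of $[V_i,V_j]$ are internal vertices of a single arc $A$. Exactly one of the two marks descends from $A$, say $V_j$. Theorem 3.3 gives
$$\big(\chi(V_j,V_i),\chi(V_i,V_j)\big)=(m_A+1,\ m_A+2f_A).$$
The right side defines a bijection from $\mathbb Z_3\times\{0,1\}$ to the ordered pairs of distinct colours.

In the limit, the point of $A$ at which $Z$ is smallest projects to the last common ancestor $s$ of $X_i$ and $X_j$ in $\mathbb K$. Since arcs have distinct minima, $s$ and $A$ determine each other. Two sample points above $s$ lie in the same branch at $s$ exactly when they lie on the same side of $A$. So each branch point of the subtree of $\mathbb K$ spanned by the samples receives an independent uniform pair of colours, as required. The convergence is joint with that of the metric, because $D$ is a function of $(d_{\mathbb T},Z)$. $\square$

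### 5.2 Step 2: Vertices converge

By Skorokhod's theorem, we may assume that Theorem 2.5, (2.4) and Lemma 5.1 hold almost surely. The rest of the argument is deterministic, and we pass to subsequences freely.

Say that $w_n=u_n(t_n)$ *tends to* $s\in\mathbb K$ if $t_n$ converges to a time that projects to $s$. Boundary vertices are said to tend to $\rho$. Every sequence of vertices has a subsequence that tends to some point.

**Lemma 5.3.** *If $w_n$ tends to $s$, then every subsequential limit of $\Phi_n(w_n)$ is a corner of $\Delta(s)$, or a corner of $\Delta(B)$ for a branch $B$ based at $s$.*

*Proof.* This is clear for boundary vertices. The components of $\mathbb K\setminus[\rho,s]$ are the branches $B$ with $s\in\bar B$, together with the at most two components above $s$. Their total mass is $1$.

Any two points $x,x'$ in one component satisfy $H(x,x')>H(s,x)$. Choose a sample point $X_j$ in each component. By (2.4) and (3.1), for every time $t$ projecting to that component, we eventually have $\chi(w_n,u_n(t))=\chi(w_n,V_j)$.

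Suppose the component is a branch $B$ with $s\in\bar B$, and choose $X_i\in\bar B$. Then $H(s,X_i)>H(X_i,X_j)$, so Observation 3.4 gives $\chi(w_n,V_j)=\chi(V_i,V_j)=\kappa(B)$ for large $n$. For a component $A$ above $s$, pass to a subsequence along which $\chi(w_n,V_j)$ is a constant $c(A)$.

By dominated convergence, the vector of proportions of vertices interior to the three regions of $w_n$ converges to
$$\Psi(s)+\sum_{A\text{ above }s}\mu(A)\,e_{c(A)}. \tag{5.1}$$
A triangulated region with $m$ interior vertices has more than $2m$ faces. Since the coordinates of both $\Phi_n(w_n)$ and (5.1) sum to $1$, it follows that $\Phi_n(w_n)$ also converges to (5.1). This proves the lemma unless $s$ is a branch point.

At a branch point, use the notation of (4.1). Let $x$ and $y$ be sample vertices whose limits lie in $B$ and $\bar B$ respectively, so that $\chi(y,x)=i$ and $\chi(x,y)=j$. Call $(a,b)=(\chi(w_n,x),\chi(w_n,y))$ the *type* of $w_n$. The limit (5.1) is $p(a,b)$.

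If $a=j$, then $y\in R_j(x)\subseteq R_j(w_n)$, so $b=j$. Similarly, $b=i$ implies $a=i$. The possible types are thus
$$(i,i),\quad(j,j),\quad(k,k),\quad(i,j),\quad(k,j),\quad(i,k). \tag{5.2}$$
These give exactly the corners of $\Delta(s)$, $\Delta(B)$ and $\Delta(\bar B)$. $\square$

### 5.3 Step 3: Edges and faces converge

By Observation 2.3 and (2.4), the two ends of a sequence of edges tend, along a subsequence, to the same point $s$.

**Lemma 5.4.** *Every subsequential limit of such edges lies in the boundary of $\Delta(s)$ or, if $s$ is a branch point, in the union of the boundaries of its four pieces.*

*Proof.* By Lemma 5.3, we may assume that $s$ is a branch point. Among the types in (5.2), only three pairs give a segment outside the stated set:
$$\{(k,j),(i,k)\},\qquad\{(k,j),(i,i)\},\qquad\{(i,k),(j,j)\}.$$

Suppose an edge of colour $c$ is directed from $w$ to $w'$. Then $R_{c\pm1}(w')\subseteq R_{c\pm1}(w)$. So the type of $w'$ equals $c$ in every coordinate in which it differs from the type of $w$. This excludes the first pair, in either direction.

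Next, suppose that adjacent vertices $w,w'$ have types $(k,j)$ and $(i,i)$. The edge $ww'$ lies in some region $R_c(y)$. Since $\chi(w,y)=j$ and $\chi(w',y)=i$, (2.1) forces $c=k$. Then $x\in R_k(w)\subseteq R_k(y)$, contradicting $\chi(y,x)=i$. The third pair is symmetric to the second. $\square$

**Proof of Theorem 1.1.** Uniform convergence of distances lets us embed all the spaces isometrically in one, so that $u_n(t)$ converges uniformly to the image of $t$ in $\mathbb S$. Almost every $x\in\mathbb S$ projects to a leaf $s$ of $\mathbb K$, and then $\Delta(s)=\{\Psi(x)\}$. So Lemma 5.3 gives (1).

Dominated convergence gives the convergence of the empirical measure. In particular, every point of $\Gamma$ is a limit of drawn vertices. Conversely, every subsequential limit of drawn vertices lies in $\Gamma$, by Lemmas 5.3 and 4.1. This proves (2).

Fix a branch $B$ and a point of $F(B)$, and let $F_n$ be a closed face of the drawing containing this point. By Lemma 5.4, every compact subset of $F(B)$ eventually meets no edge. So any subsequential limit $F$ of $F_n$ is a triangle containing $F(B)$.

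We may assume that the three vertices of $F_n$ tend to one point $s$. By Lemma 5.4, either $F=\Delta(s)$, or $s$ is a branch point and $F$ is the closure of a union of some of its four pieces. By (2), the interior of $F$ contains no point of $\Gamma$. Lemma 4.1 then shows that $F$ contains no triangle $\Delta(B')$. Since $F$ is not a parallelogram, it is the closure of a single $F(B')$, and hence of $F(B)$. Together with (4.2) and Scheffé's lemma, this proves (4).

Finally, Lemma 5.4 shows that all limits of edges lie in $\Delta\setminus\bigcup_BF(B)$. By (4.2) this set has empty interior, so it is the closure of the union of the boundaries of the $F(B)$. By (4), each such boundary is a limit of drawn edges. This proves (3). $\square$

## 6 Winding numbers

Fix an interior vertex $v$, and use the notation of Section 3. Let $\xi_0$ be the first corner of $v$. An interior edge not incident with $v$ *spans* $v$ if its tail corner precedes $\xi_0$ and its head corner follows $\xi_0$. For a path $Q$, let $J(Q)$ be the number of spanning edges that it traverses forwards, minus the number that it traverses backwards.

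We prove Theorem 1.3 in three steps.

1. **An angle function.** We express the winding of a path through the labels and $J$.
2. **Exposed ancestors.** If a geodesic has large $J$, then many ancestors of $v$ have a special property.
3. **Counting exposed ancestors.** The number of such ancestors has exponential tails.

### 6.1 Step 1: An angle function

Choose a continuous map $\vartheta$ from the triangulated disc, minus $v$, to $\mathbb R/3\mathbb Z$. We require it to equal $c$ on $P^c(v)$, and to take values in $(c,c+1)$ on the rest of the region between $P^c(v)$ and $P^{c+1}(v)$. For a curve $Q$ avoiding $v$, let $\omega(Q)$ be the decrease along $Q$ of a continuous lift of $\vartheta$.

Every edge $e$ avoiding $v$ has $|\omega(e)|\le1$. A clockwise simple closed curve has $\omega=-3$ if it surrounds $v$, and $\omega=0$ otherwise. If $G$ is a geodesic from $v$ to the boundary, and $G^\circ$ is $G$ without its two end vertices, then
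$$\omega(G^\circ)=3\operatorname{wind}(G,P^c(v))+O(1). \tag{6.1}$$

**Lemma 6.1.** *If $Q$ is a path from $x$ to $y$ through interior vertices other than $v$, then*
$$\omega(Q)=g(x)-g(y)-3J(Q)+O(1).$$

*Proof.* First consider the tree path $[v,y]$, ignoring its first edge. For $g(y)\le m\le\ell(v)$, let $b_m$ be its first vertex labelled $m$. These vertices cut the path into stretches. The internal vertices of the stretch starting at $b_m$ have $g=m$, so they avoid $P^m(v)$ by Lemma 3.1. Each stretch therefore contributes $O(1)$ to $\omega$.

All but at most four stretches run from $b_m$ to $b_{m-1}$ and are of one of two kinds.

- Both ends are on the spine, and $b_m\ne v$. The ends lie on $P^m(v)$ and $P^{m-1}(v)$, and the stretch avoids $P^{m+1}(v)$ by Lemma 3.2(1).
- We have $m\le g(v\wedge y)-2$. By Lemma 3.2(2) and (3), the ends lie on $P^{m+1}(v)$ and $P^m(v)$, and the stretch avoids $P^{m+2}(v)$.

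Each of these contributes exactly $1$. So $\omega([v,y])=\ell(v)-g(y)+O(1)$.

Divert tree paths that pass through $v$ along a small circle around $v$, in the direction that avoids the corner $\xi_0$. Then $\omega$ is additive along tree paths, and $\omega([x,y])=g(x)-g(y)+O(1)$ for all interior $x,y\neq v$.

A directed edge outside the tree, followed by the tree path back to its tail, is a clockwise simple closed curve. It surrounds $v$ exactly when the edge spans $v$. Summing over the edges of $Q$ proves the lemma. $\square$

### 6.2 Step 2: Exposed ancestors

Let $K$ be an absolute constant, to be fixed in the proof of Lemma 6.2. We define a *sweep* along the contour, which will bound how quickly an almost geodesic path can advance. It produces corners $\sigma_i$ for decreasing $i$.

Put $\sigma_i=\xi_0$ for $i\ge\ell(v)+K$. Given $\sigma_{i+1}$, let $\eta_i$ be the first corner from $\sigma_{i+1}$ onwards whose vertex has label at most $i-K$, or the last corner of the contour if there is none. Let $y$ be the vertex of $\eta_i$.

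- If $y$ is on the spine, put $\sigma_i=\eta_i$.
- Otherwise, among the ancestors of $y$ that are off the spine and have label at most $i+K$, take the one closest to the root. Let $S_i$ be its subtree, and let $\sigma_i$ be the corner immediately after $S_i$.

Every ancestor of the vertex of $\sigma_{i+1}$ is on the spine or has label greater than $i+K$. So $S_i$ lies entirely after $\sigma_{i+1}$, and its root has label in $[i-K,i+K]$. To *prune* $S_i$ is to replace it by a path from its root whose labels decrease in unit steps to $i-K$. Pruning does not change where the sweep finds any of these subtrees.

An interior strict ancestor $z$ of $v$ is *exposed* if every vertex visited by the contour, from $\xi_0$ until the next corner of $z$, either has label greater than $\ell(z)-K$ or lies in some $S_i$ with $i>\ell(z)$. Let $N(v)$ be the number of exposed ancestors of $v$.

**Lemma 6.2.** *For a suitable $K$, we have $\delta(v)\le C(1+N(v))$.*

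*Proof.* Let $G$ be a geodesic from $v$ to the boundary. If $|G|\le2$, then $\ell(v)\le6$ and the bound is trivial. Otherwise put $J=J(G^\circ)$. Observation 2.3, Lemma 6.1 and (2.2) give
$$\ell(v)-3J+O(1)=\omega(G^\circ)\le d(v)\le\ell(v). \tag{6.2}$$
So $J\ge-O(1)$, and by (6.1) and (2.2) both terms in the definition of $\delta(v)$ are $O(1+|J|)$. It suffices to show that $N(v)\ge J/2$ when $J$ is large.

List the spanning edges in their order along $G^\circ$. At least $J-1$ consecutive pairs in this list are both traversed forwards. Between the two edges of such a pair, $G^\circ$ moves from a corner after $\xi_0$ to a corner before $\xi_0$ without using a spanning edge. Only spine vertices have corners on both sides of $\xi_0$, so it must visit the spine.

Let $Q$ be the subpath that begins with the first edge of the pair and ends at the next spine vertex $z$. It arrives at $z$ in a corner after $\xi_0$. The paths $Q$ obtained from different pairs are edge-disjoint and have distinct final vertices.

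The *defect* $|Q|-\omega(Q)$ of a path is nonnegative and additive. By (6.2), $G^\circ$ has defect at most $3J+O(1)$. So for large $J$, at least $J/2$ of the paths $Q$ have defect at most $7$. Fix one of these, put $j=\ell(z)$, and write its vertices in order as $x_{j+p},\dots,x_{j+1},x_j=z$. We show that $z$ is exposed.

**Claim 6.3.** *There is an absolute constant $K_0$ such that $|\ell(x_i)-i|\le K_0$ for all $i$.*

*Proof.* Lemma 6.1 gives $g(x_i)-g(z)=i-j+O(1)$. So there is an integer constant $C_0$ such that $g$ takes different values at any two vertices that are $C_0$ steps apart on $Q$.

If $\ell(x_i)>g(x_i)+3C_0$, then Observation 2.3 shows that $g$ is constant within distance $C_0$ of $x_i$. When $p\ge2C_0$ this is impossible. Then $\ell=g+O(1)$ on $Q$, and the claim follows. When $p<2C_0$, the claim is immediate from Observation 2.3. $\blacksquare$

Take $K_0$ to be an integer, and set $K=K_0+4$. We show by downward induction that, for $i>j$, the path $Q$ leaves $x_i$ at a corner no later than $\sigma_i$. This holds for $i=j+p$, since the first edge starts before $\xi_0$.

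Suppose it holds for $i+1$. By Observation 2.3, all vertices visited between the two corners of the edge $x_{i+1}x_i$ have labels greater than $i-K$. So $Q$ arrives at $x_i$ no later than $\eta_i$. Suppose that $i>j$ and that $x_i$ has a corner after $\eta_i$. Then $\eta_i$ lies in the subtree of $x_i$. As $x_i$ is off the spine and has label at most $i+K$, it belongs to $S_i$. In all cases, no corner of $x_i$ comes after $\sigma_i$, which completes the induction.

In particular, $Q$ arrives at $z$ no later than $\eta_j$. Every corner from $\xi_0$ up to but excluding $\eta_j$ has vertex label greater than $j-K$, or lies in some $S_i$ with $i>j$. So $z$ is exposed. $\square$

### 6.3 Step 3: Counting exposed ancestors

**Lemma 6.4.** *For all $n,p\ge1$,*
$$\sum_{\tau\in\mathcal W_n}\sum_v\binom{N(v)}p\le C^p\alpha^nn^{-3/2}.$$

*Proof.* We count *configurations* $(\tau,v,z_1,\dots,z_p)$, where the $z_s$ are distinct exposed ancestors of $v$, listed starting from the root. Put $j_s=\ell(z_s)$ and $j_0=0$.

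A *shape* is a labelled tree with root label $0$. Equivalently, it is a plane tree with two stems at each vertex and a distinguished corner. Its *range* $R$ is the number of distinct corner labels. By Lemma 2.4, there are $O(\alpha^mm^{-3/2})$ shapes with $m$ vertices, and their ranges sum to $O(\alpha^mm^{-7/6})$. We encode each configuration by a list of shapes, each with one further parameter.

Delete the spine edge from each $z_s$ to its child. This leaves labelled trees $\tau_0,\dots,\tau_p$, and the root of $\tau_s$ has label within $1$ of $j_s$. Mark the corner of $\tau_s$ at which $\tau_{s+1}$ was attached, and mark $\xi_0$ in $\tau_p$.

For $s\ge1$, call a subtree $S_i\subseteq\tau_s$ *deep* if $i>j_s$ and $S_i$ contains a label at most $j_s-K$. Prune all deep subtrees. Since $z_s$ is exposed, every vertex of the pruned $\tau_s$ that is visited from the marked corner onwards has label greater than $j_s-K$. This also holds trivially for $s=0$.

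*Encoding a pruned tree.* Give the root of the pruned $\tau_s$ a line of $K+4$ new ancestors, each labelled one less than its child. The final corner now has a smaller label than every other corner from the marked one onwards. Reroot at the marked corner to obtain a shape.

In the contour of this shape, the former root corner is the first corner with its label. Since the labels of $\tau$ are nonnegative, this label exceeds the smallest corner label by at most $j_s+O(1)$. So, given $j_s$, a shape of range $R$ arises from at most $\min(R,j_s+O(1))$ pruned trees, up to a shift of labels. The shift is fixed by the marked corner of $\tau_{s-1}$, or by the root label when $s=0$.

*Encoding a deep subtree.* We record $S_i$ as a shape, together with $i$. Let $b$ be the difference between its root label and its smallest vertex label. The smallest label lies in $[1,j_s-K]$, and the root label is within $K$ of $i$. Hence
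$$\max(j_s,\,b-K)<i\le j_s+b .$$
Again there are at most $\min(R,j_s+O(1))$ possibilities.

These data determine the configuration. We glue the pruned trees together, run the sweep to locate the pruned subtrees, and restore them.

Suppose $\tau_s$ has $q_s$ deep subtrees, and put $r=p+\sum_sq_s$. List the shapes in order of increasing $s$, with the deep subtrees of $\tau_s$ following $\tau_s$ in any order. Each configuration then has $\prod_sq_s!$ distinct encodings. Let the listed shapes have sizes $m_0,\dots,m_r$ and ranges $R_0,\dots,R_r$. Note that $n\le\sum_am_a\le n+O(r)$.

Each $j_s$ is at most a constant times the sum of the ranges listed before $\tau_s$. So the number of choices of parameters for a given list of shapes is at most
$$C^r\prod_{a=1}^r\min(R_a,\ R_0+\dots+R_{a-1})\ \le\ (2C)^r\,\frac{R_0R_1\cdots R_r}{R_0+\dots+R_r}.$$
Here we used $\min(x,y)\le2xy/(x+y)$, after which the product telescopes.

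The denominator lets us drop any one factor $R_a$. We drop that of a largest shape, which has at least $n/(r+1)$ vertices. For given $q_1,\dots,q_p$, the number of encodings is therefore at most
$$C^r\alpha^{n+O(r)}(r+1)^{5/2}\,n^{-3/2}\Big(\sum_{m\ge1}m^{-7/6}\Big)^r\le C_1^r\,\alpha^nn^{-3/2}$$
for an absolute constant $C_1$. Dividing by $\prod_sq_s!$ and summing over $q_1,\dots,q_p$ gives at most $(C_1e^{C_1})^p\alpha^nn^{-3/2}$ configurations. $\square$

**Proof of Theorem 1.3.** There are $\Theta(\alpha^nn^{-3/2})$ pairs $(\tau,v)$. So Lemma 6.4 gives $\mathbf E\binom{N(V)}p\le C^p$ for all $p\ge1$, and hence
$$\mathbf E\Big(1+\frac1{2C}\Big)^{N(V)}\le2 .$$
Lemma 6.2 and Markov's inequality give the tail bound. The bound on $\max_v\delta(v)$ follows by a union bound over the $n$ interior vertices. $\square$

## 7 Notation

| Symbol | Meaning | Section |
|---|---|---|
| $P^c(v)$, $R_c(v)$ | Monochromatic paths and regions of $v$ | 2.1 |
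| $\chi(v,w)$ | Index of the region of $v$ containing $w$ | 2.1 |
| $\ell$, $h(x,y)$ | Labels, and the smallest label on $[x,y]$ | 2.2 |
| $Z$, $H(x,y)$ | Their scaling limits | 2.3 |
| $\mathbb T$, $\mathbb S$, $\mathbb K$ | Brownian tree, sphere and cactus | 2.3 |
| $g(x)$ | $h(v,x)$, for a fixed vertex $v$ | 3.1 |
| $P_k$ | The part of the paths from $v$ with edge label $k$ | 3.1 |
| $\Psi$, $\nu$, $\Gamma$ | Limiting drawing, vertex measure and gasket | 1 |
| $\Delta(s)$, $\Delta(B)$, $F(B)$ | Triangles of the gasket | 4.1 |
| $\omega(Q)$, $J(Q)$ | Angle along $Q$, and its net number of spanning edges | 6 |
| $N(v)$ | Number of exposed ancestors of $v$ | 6.2 |
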